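# Smooth toroidal equilibria in an open set of domains, and Beltrami fields with nonconstant factor and no symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Around every closed embedded curve in $\mathbb R^3$ we find an open set of solid tori, each of which carries smooth, nowhere vanishing magnetohydrostatic equilibria with nested invariant tori and with a nonconstant pressure that vanishes on the boundary. Thus Grad's conjecture fails stably under perturbation of the domain. Each of these domains also carries a Beltrami field with nonconstant proportionality factor. We further obtain real-analytic Beltrami fields of every knot type, with no Euclidean symmetry, whose factor has nested toroidal level sets. We treat the proportionality factor as an unknown. We show that it supplies exactly the freedom needed to keep all field lines closed.

## 1. Introduction

An *equilibrium* in a compact domain $\Omega\subset\mathbb R^3$ is a solution of
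$$\operatorname{curl}B\times B=\nabla p,\qquad \operatorname{div}B=0,\qquad B\text{ tangent to }\partial\Omega. \tag{1}$$
Equivalently, $B$ is a steady Euler flow with Bernoulli function $-p$. A nonvanishing solution with constant $p$ is a *Beltrami field*: $\operatorname{curl}B=fB$, and the factor $f$ is a first integral. We consider two problems.

**Problem A.** Is there an open set of solid tori, each carrying a smooth nonvanishing equilibrium with nested invariant tori and a nonconstant pressure that is constant on the boundary?

Grad [13] found it "very unlikely that there exist a general class of toroidal equilibria with smooth $p$". Problem A asks for such a class with the boundary prescribed. Nonvanishing excludes Gavrilov's compactly supported axisymmetric flows [11], which fit inside any domain.

**Problem B.** Must a Beltrami field on a solid torus have a Euclidean symmetry if the level sets of its factor are nested tori?

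This is the force-free counterpart of Grad's conjecture; compare [1].

### Previous results

Lortz [18] constructed equilibria with closed field lines in domains with a mirror symmetry. Their pressure levels need not be nested tori. Bruno and Laurence [4] and Enciso, Luque and Peralta-Salas [8] treated non-symmetric domains, but with stepped pressure and current sheets. Drivas, Elgindi and Ginsberg [6] found smooth examples in a periodic cylinder that retain a reflection symmetry.

The symmetry formulation of Grad's conjecture was disproved in 2026 by Gómez-Serrano, Liehr and Taylor [12], and with explicit solutions by Landreman [16]. Lacy and Sato [15] gave an analytic unknotted example with trivial symmetry group. Enciso, Peñafiel-Tomás and Peralta-Salas [9] gave $C^\infty$ examples of every knot type, with trivial symmetry group and prescribed constant rotational transform. In all these counterexamples the boundary is produced by the construction, so they do not answer Problem A.

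For Problem B, Enciso and Peralta-Salas [10] proved that most nonconstant functions $f$ admit no Beltrami field, even locally. Clelland and Klotz [5] showed that nevertheless a generic local analytic Beltrami field has nonconstant factor. Nonconstant factors also occur when field lines cross the boundary [3, 14]. Abe [1] proved that an axisymmetric factor with a regular toroidal level set forces the field to be axisymmetric. Non-symmetric fields with nested invariant tori have recently been found for $f=0$ [17, 21] and announced for constant $f$ [23]. We know of no earlier example with nonconstant $f$.

### New results

Call a function *nested* on a solid torus $V$ if it is constant on $\partial V$, its critical set in $V$ is one core curve with definite transverse Hessian, and all its other level sets in $V$ are tori.

Fix a smooth embedded closed curve $\Gamma\subset\mathbb R^3$, a rational number $\iota\in(0,1)$ with reduced denominator $n\ge3$, and $\eta\in(0,1)$.

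**Theorem 1.** There are a tubular neighbourhood $\Omega_0$ of $\Gamma$, within distance $\eta$ of $\Gamma$, and a number $r_0>0$ with the following property. Let $\Xi$ be *any* smooth diffeomorphism of $\mathbb R^3$ with $\|\Xi-\mathrm{id}\|_{C^{13}}<r_0$. Then $\Omega=\Xi(\Omega_0)$ carries the following solutions of (1).

**(a)** A Beltrami field whose factor is nested on a solid torus occupying at least the fraction $1-\eta$ of the volume of $\Omega$.

**(b)** A continuous family of equilibria $(B_\lambda,p_\lambda)$, $0<\lambda<\lambda_0$, tending to the field in (a) as $\lambda\to0$, with $p_\lambda=0$ near $\partial\Omega$. The set $\{p_\lambda>0\}$ is an open solid torus occupying at least the fraction $1-\eta$ of the volume, and $p_\lambda$ is nested on $\{p_\lambda\ge c\}$ for every $0<c<\max p_\lambda$.

All these fields are $C^\infty$ up to the boundary and vanish nowhere. Each has a closed field line, the axis, whose complement in $\Omega$ is foliated by invariant tori, including $\partial\Omega$. The return map of a meridian disc is conjugate to the rotation by $2\pi\iota$.

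**Theorem 2.** Within Hausdorff distance $\eta$ of $\Gamma$ there is a solid torus $V$, of the knot type of $\Gamma$, carrying a nonvanishing Beltrami field that is real analytic near $V$ and whose factor is nested on all of $V$. Likewise, there is such a solid torus carrying a nonvanishing real-analytic equilibrium whose pressure is nested on all of it.

If no nontrivial isometry preserves $\Gamma$ and $\eta$ is small, then no nontrivial isometry preserves these solid tori.

So the answer to Problem A is yes, and the answer to Problem B is no. Theorem 2 also gives analytic knotted examples with pressure, where [9] gives smooth ones.

Our fields have constant rational rotational transform, and the tubes are thin. We obtain $\nabla p\ne0$ on the boundary in Theorem 2, but not on the prescribed boundary of Theorem 1.

### The idea

We treat $f$ as an unknown. In a local parallel, Clelland and Klotz write the Beltrami equation as $d\alpha=f\beta$, $d\beta=0$, in a coframe adapted to the first integral $f$. They observe that this system, overdetermined when $f$ is given, becomes determined when $f$ is an unknown. Local solutions then depend on three functions of two variables, against two for constant $f$ [5, Theorems 1.1 and 1.2].

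A similar extra function appears in our global problem. If all field lines are closed, $f$ is a free function on the disc of field lines. The obstruction to keeping the lines closed is an area-preserving return map near the identity, which also amounts to one function on that disc. Lemma 4 shows that the first can always cancel the second, with no loss of derivatives.

We also use Lagrangian coordinates in the manner of Ebin and Marsden [7], a counterterm as in KAM theory, Lortz's choice of pressure as a function of the period [18], Angenent's parameter trick [2], and near-axis expansions in the tradition of Mercier [19] and Weitzner [22].

## 2. A closing theorem

Let $\mathbb T=\mathbb R/\mathbb Z$, let $D$ be the closed unit disc, and put $M=D\times\mathbb T$ and $M'=2D\times\mathbb T$. Points are $x=(y,t)$, and $(\rho,\theta)$ are polar coordinates for $y$. We write vectors as $w=(w',w^3)$ and set
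$$e_3=(0,0,1),\qquad \sigma=dy^1\wedge dy^2,\qquad \langle w\rangle=\int_0^1w\,dt.$$
The symbols $\nabla$ and $\operatorname{div}$ now refer to these coordinates, and $\|\cdot\|_k$ is the $H^k$ norm.

For a metric $g$ put $J=\sqrt{\det g}$. To a vector field $B$ we attach the forms $\alpha=g(B,\cdot)$ and $\beta=i_B(J\,\sigma\wedge dt)$. The equations in (1) become
$$i_B\,d\alpha=dp,\qquad d\beta=0. \tag{2}$$

**Theorem 3.** There is an absolute integer $N$ with the following property. Let $\Lambda\ge2$. Let $g$ be a smooth metric on $M'$, and let $T_0>0$, $F_0$, $P$ be smooth functions on $2D$, $D$, $\mathbb R$ respectively. Let $\alpha_0,\beta_0$ be the forms of $B_0=T_0^{-1}\partial_t$, and put
$$\mathcal E=\|d\alpha_0-F_0\sigma\|_{C^{10}(M)}+\|d\beta_0\|_{C^{10}(M)}+\|P\|_{C^{10}[0,2\Lambda]}.$$
Suppose that the $C^{12}$ norms of $g,g^{-1},T_0,T_0^{-1}$ are at most $\Lambda$, and that
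$$\mathcal E+\|F_0\|_{C^{10}}\le\Lambda^{-2N}.$$
Then there are a smooth diffeomorphism $X=\mathrm{id}+\xi$ of $M$ and smooth functions $T>0$, $F$ on $D$ such that
$$B=X_*(T^{-1}\partial_t),\qquad p=P(T)\circ X^{-1}$$
solve (2), with
$$X^*d\alpha=TP'(T)\,dt\wedge dT+F\sigma, \tag{3}$$
$$\|\xi\|_{C^3}+\|T-T_0\|_{C^2}+\|F-F_0\|_{C^2}\le\Lambda^N\mathcal E. \tag{4}$$
Moreover:

1. The solution depends continuously on $P\in C^{10}$ in these norms.
2. If $g,T_0,F_0$ are invariant under a map $\mathcal R(y,t)=(Ry,t+t_0)$ with $R$ a rotation, then $X$ commutes with $\mathcal R$ and $T,F$ are invariant.
3. If $g,T_0,F_0,P$ are real analytic, the solution is real analytic in the interior.

In §§3–5, $A\lesssim A'$ means $A\le\Lambda^CA'$ with an absolute exponent $C$ independent of $N$. A quantity is *small* if it is $\lesssim\mathcal E+\|F_0\|_{C^{10}}$. Only finitely many such exponents occur. We choose $N$ last, so that small terms can be absorbed.

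## 3. The linear problem

Let $\mathcal Z^4$ be the space of closed $H^4$ two-forms on $M$. For a symmetric matrix field $G$, we regard $Gw$ as the one-form $G_{ij}w^jdx^i$.

We use the classical div–curl theorem [20, Chapter 3]. Since $H^2_{dR}(M)=0$ and $dt$ spans $H^1_{dR}(M)$, it says that
$$w\mapsto\Big(d(Iw),\ \operatorname{div}w,\ y\cdot w'|_{\partial M},\ \int_Mw^3\Big)$$
is an isomorphism from $H^5(M)^3$ onto the space of $(r,q,\ell,c)\in\mathcal Z^4\times H^4(M)\times H^{9/2}(\partial M)\times\mathbb R$ with $\int_Mq=\int_{\partial M}\ell$.

**Lemma 4.** Let $G$ be smooth, symmetric and positive definite, with $\|G\|_{C^5}+\|G^{-1}\|_{C^0}\lesssim1$. Let $r,q,\ell,c$ lie in the spaces above, and let $\bar w\in H^5(D)^2$ satisfy $\operatorname{div}\bar w=\langle q\rangle$ in $D$ and $y\cdot\bar w=\langle\ell\rangle$ on $\partial D$. Then the system
$$d(Gw)-\varphi\sigma=r,\quad \operatorname{div}w=q,\quad \langle w'\rangle=\bar w,\quad y\cdot w'|_{\partial M}=\ell,\quad \int_Mw^3=c \tag{5}$$
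has a unique solution $(w,\varphi)\in H^5(M)^3\times H^4(D)$. Its norm is $\lesssim$ the norm of the data.

*Proof.* **Step 1: $G=I$.** The system splits into its $t$-average and its mean-zero part. The div–curl theorem solves the mean-zero part uniquely. For the average, write $\langle r\rangle=r_{12}\sigma+\mu\wedge dt$, where $\mu$ is a closed one-form on $D$. The equations are
$$\langle w'\rangle=\bar w,\qquad \varphi=\partial_1\bar w^2-\partial_2\bar w^1-r_{12},\qquad d\langle w^3\rangle=\mu,\qquad\int_D\langle w^3\rangle=c.$$
They have a unique solution with the stated regularity.

For general $G$, subtract this solution. We are reduced to the first equation in (5), with a new $r\in\mathcal Z^4$, for $w$ in the space $W$ defined by the other four equations with zero data. By the method of continuity along $(1-\lambda)I+\lambda G$, it suffices to prove
$$\|w\|_5+\|\varphi\|_4\lesssim\|r\|_4\qquad\text{for }(w,\varphi)\in W\times H^4(D). \tag{6}$$

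**Step 2: tangential derivatives.** Let $\mathcal N$ be the $L^2$ closure of the space of one-forms
$$\zeta_1(y)dy^1+\zeta_2(y)dy^2+d\psi+c\,dt,\qquad \zeta_i\in L^2(D),\ \psi\in H^1(M),\ c\in\mathbb R.$$
For $w\in W$, the two-form $\hat w=i_w(\sigma\wedge dt)$ satisfies $\int_M\nu\wedge\hat w=0$ for all $\nu\in\mathcal N$.

Write $r=d\chi$ with $\|\chi\|_5\lesssim\|r\|_4$. Since $\varphi\sigma$ has a primitive on $D$, the first equation in (5) gives $Gw-\chi\in\mathcal N$.

The flows of
$$Z_1=(1-\rho^2)\partial_{y^1},\quad Z_2=(1-\rho^2)\partial_{y^2},\quad Z_3=\partial_\theta,\quad Z_4=\partial_t \tag{7}$$
preserve $M$ and $\mathcal N$. They therefore also preserve the annihilator of $\mathcal N$ under the wedge pairing. Taking difference quotients, we obtain
$$\int_M\mathcal L(Gw-\chi)\wedge\mathcal L\hat w=0$$
for every product $\mathcal L$ of $k\le5$ Lie derivatives along the $Z_i$. On components, $\mathcal L$ acts as the corresponding product $Z^I$ plus lower-order terms. Positivity of $G$ gives
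$$\|Z^Iw\|_0\lesssim\|r\|_4+\|w\|_{k-1}, \tag{8}$$
where the last term is absent for $k=0$. This controls all derivatives of order $k$ on $\{\rho\le\frac12\}$. On the collar $\{\rho\ge\frac12\}$ it controls those containing no $\partial_\rho$.

**Step 3: normal derivatives.** On the collar we use components in the coordinates $(\rho,\theta,t)$. Suppose that the derivatives of order $k$ with at most $j$ factors $\partial_\rho$ are bounded by the right side of (8). Call any term with this bound *controlled*.

Let $\partial^I$ have order $k-1$, with $j$ factors $\partial_\rho$, and put $z=\partial^I\partial_\rho w$. Apply $\partial^I$ to $\operatorname{div}w=0$ and to the $(\rho,t)$ and $(\rho,\theta)$ components of $d(Gw)-\varphi\sigma=r$. We find that
$$z^\rho,\qquad (Gz)_t,\qquad (Gz)_\theta-\partial^I(\rho\varphi)$$
are controlled. Now integrate the identity
$$G(z,z)=z^\rho(Gz)_\rho+z^\theta(Gz)_\theta+z^t(Gz)_t.$$
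The term $z^\theta\,\partial^I(\rho\varphi)$ integrates to zero, because $\langle z^\theta\rangle=0$ and $\varphi$ is independent of $t$. Hence $z$ is controlled.

Induction on $j$ gives $\|w\|_k\lesssim\|r\|_4+\|w\|_{k-1}$. Induction on $k$ bounds $\|w\|_5$, and the equation then bounds $\|\varphi\|_4$. This proves (6). ∎

## 4. Proof of Theorem 3: existence

### The equations

The unknown is $u=(\xi,v,\tau,\varphi,\kappa)$ in
$$\mathcal U=\{\xi\in H^5(M)^3:\partial_t\xi\in H^5\}\times H^5(M)^3\times H^5(D)\times H^4(D)\times(H^6\cap H^1_0)(D).$$
Put
$$X=\mathrm{id}+\xi,\quad Y=y+\xi',\quad b=T_0(Y)^{-1}e_3+v,\quad T=T_0+\tau,\quad F=F_0+\varphi.$$
Here $b$ stands for $B\circ X$. The forms standing for $X^*\alpha$ and $X^*\beta$ are
$$a=g_{ij}(X)\,b^j\,dX^i,\qquad \omega(V_1,V_2)=J(X)\det(b,DX\,V_1,DX\,V_2).$$
Let $\bar J=\langle J\rangle$, and define $\mathcal F(u)$ by
$$\begin{aligned}
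\mathcal F_1&=\partial_tX-Tb-(\nabla\kappa,0), &\mathcal F_2&=\big\langle\xi+\tfrac12|\xi'|^2(y,0)\big\rangle,\\
\mathcal F_3&=da-TP'(T)\,dt\wedge dT-F\sigma,\qquad &\mathcal F_4&=d\omega,\\
\mathcal F_5&=Y\cdot\partial_tY|_{\partial M}, &\mathcal F_6&=\int_M\bar Jv^3.
\end{aligned}$$
The function $\kappa$ is a counterterm, which will turn out to vanish. The equation $\mathcal F_2=0$ fixes the labelling of the field lines. The target space is
$$\mathcal V=H^5(M)^3\times H^5(D)^3\times\mathcal Z^4\times H^4(M)\times\{\ell\in H^{9/2}(\partial M):\langle\ell\rangle=0\}\times\mathbb R.$$

No second derivatives of $X$ occur, because
$$\begin{aligned}
da&=X^*d\alpha_0+d\big(g_{ij}(X)v^j\big)\wedge dX^i,\\
d\omega&=X^*d\beta_0+\sum_{(i,j,k)\text{ cyclic}}d\big(J(X)v^i\big)\wedge dX^j\wedge dX^k.
\end{aligned}\tag{9}$$
On a ball $\|u\|\le\Lambda^{-C}$ we have $X(M)\subset\operatorname{int}M'$ and $0<T<2\Lambda$. Since $H^4$ and $H^5$ are algebras, $\mathcal F$ is a $C^\infty$ map from this ball to $\mathcal V$, with $\|D^2\mathcal F\|\lesssim1$. Also $\|\mathcal F(0)\|\lesssim\mathcal E$.

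### The linearization

The quantities $d\alpha_0$, $d\beta_0$ and $P$ are small in $C^{10}$. So is $J-\bar J$, because $d\beta_0=T_0^{-1}\partial_tJ\,\sigma\wedge dt$. By (9), $D\mathcal F(0)$ therefore differs by a small operator from the operator $L$ given by
$$\begin{aligned}
L_1&=\partial_t\xi-T_0v-T_0^{-1}(\tau-\xi'\cdot\nabla T_0)e_3-(\nabla\kappa,0),\qquad &L_2&=\langle\xi\rangle,\\
L_3&=d(gv)-\varphi\sigma, &L_4&=\operatorname{div}(\bar Jv),\\
L_5&=y\cdot\partial_t\xi'|_{\partial M}, &L_6&=\int_M\bar Jv^3.
\end{aligned}$$

**Lemma 5.** $L:\mathcal U\to\mathcal V$ is invertible, and $\|L^{-1}\|\lesssim1$.

*Proof.* Consider $Lu=(r_1,\dots,r_6)$. Put $w=\bar Jv$, $G=g/\bar J$ and $m=\bar J/T_0$. Averaging the horizontal part of the first equation forces
$$\langle w'\rangle=\bar w:=-m\big(\nabla\kappa+\langle r_1'\rangle\big).$$
Averaging the fourth forces $\operatorname{div}\bar w=\langle r_4\rangle$. This is an elliptic Dirichlet problem, and it determines $\kappa\in H^6\cap H_0^1$.

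Given the first equation, the fifth is equivalent to
$$y\cdot w'=\ell:=m\,(r_5-y\cdot\nabla\kappa-y\cdot r_1')\quad\text{on }\partial M.$$
Since $\langle r_5\rangle=0$, we have $\langle\ell\rangle=y\cdot\bar w$. Lemma 4 now determines $w$ and $\varphi$.

The average of the third component of the first equation, together with $\langle\xi\rangle=r_2$, determines $\tau\in H^5(D)$. The first equation then prescribes $\partial_t\xi'$, and afterwards $\partial_t\xi^3$, as mean-zero $H^5$ functions. With $\langle\xi\rangle=r_2$ this determines $\xi$. The constants in each step are polynomial in $\Lambda$. ∎

For $N$ large, $u\mapsto u-L^{-1}\mathcal F(u)$ is a contraction of a ball of radius $\Lambda^{-C}$. Its fixed point satisfies
$$\mathcal F(u)=0,\qquad\|u\|\lesssim\mathcal E,$$
and $D\mathcal F(u)$ is invertible. Sobolev embedding gives (4). The fixed point depends continuously on $P$. Under the symmetry hypothesis, $L$ and $\mathcal F$ are equivariant, so the iterates starting at $0$ are invariant. This proves assertions 1 and 2.

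### The counterterm vanishes

Since $d\omega=0$, the one-form $\mu=\langle i_{\partial_t}\omega\rangle$ on $D$ is closed. By $\mathcal F_1=0$,
$$\mu(V)=\big\langle J(X)\det\big(b,(\nabla\kappa,0),DX\,V\big)\big\rangle.$$
Thus $\mu=m(\partial_1\kappa\,dy^2-\partial_2\kappa\,dy^1)$, up to a pointwise error that is a small multiple of $|\nabla\kappa|$. As $\kappa=0$ on $\partial D$,
$$0=\int_Dd(\kappa\mu)=\int_Dd\kappa\wedge\mu\ge\frac12\int_Dm|\nabla\kappa|^2.$$
Hence $\kappa=0$.

### The boundary is preserved

On $\partial M$, the equation $\mathcal F_5=0$ says that $|Y|$ is independent of $t$. Also $0=y\cdot\mathcal F_2'=\frac12\langle|Y|^2-1\rangle$ there. So $X(\partial M)\subset\partial M$.

Since $|D\xi|<\frac12$, the lift of $X$ to the convex set $D\times\mathbb R$ is injective, and $X$ is an embedding. The set $X(\partial M)$ is open and closed in $\partial M$, so it equals $\partial M$. Thus $X(M)$ is the compact region of $\mathbb R^2\times\mathbb T$ bounded by $\partial M$, which is $M$.

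Now $B=b\circ X^{-1}$ equals $X_*(T^{-1}\partial_t)$, and is tangent to $\partial M$. The equation $\mathcal F_4=0$ gives $d\beta=0$, and $\mathcal F_3=0$ gives (3). Contracting (3) with $T^{-1}\partial_t$ yields $X^*(i_Bd\alpha)=dP(T)$. This proves (2).

## 5. Proof of Theorem 3: regularity

### Interior and tangential regularity

For $h\in\mathbb R^4$ near $0$, let $S_h$ be the composition of the time-$h_i$ flows of the fields (7). It has the form $(y,t)\mapsto(s_h(y),t+h_4)$. It acts on $\mathcal U$ and $\mathcal V$ by composition of components, except that we use pull-back of forms on $\mathcal Z^4$. Set
$$\mathcal F^h(\tilde u)=S_h^*\,\mathcal F(\tilde u\circ S_h^{-1}).$$

By the chain rule, $\tilde u$ is not composed with $S_h$ anywhere in the resulting expression. The expression is built from derivatives, products, averages, a trace, an integral, and substitution of $(\tilde\xi,\tilde\tau)$ into smooth functions of $(h,x,\tilde\xi,\tilde\tau)$. It is therefore jointly $C^\infty$ in $(h,\tilde u)$. For analytic data these functions extend holomorphically, and it is jointly analytic.

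The map $h\mapsto u\circ S_h$ is continuous into $\mathcal U$ and solves $\mathcal F^h=0$. By the implicit function theorem it is smooth, or analytic, respectively. At an interior point $x$, the map $h\mapsto S_h(x)$ is an analytic submersion. Hence $u$ is smooth, or analytic, in the interior. This proves assertion 3. We also obtain
$$\partial_\theta^i\partial_t^ju\in\mathcal U\quad\text{for all }i,j. \tag{10}$$

### Normal regularity

Let $\mathcal A^k$ be the algebra of functions on the closed collar $\{\frac12\le\rho\le1\}$ whose derivatives $\partial_\rho^l\partial_\theta^i\partial_t^j$ are continuous for $l\le k$ and all $i,j$. By (10), $\xi,v,\tau\in\mathcal A^1$. Suppose that they lie in $\mathcal A^k$, and put
$$U=(z,w,\varpi,\varphi)=(\partial_\rho\xi,\partial_\rho v,\partial_\rho\tau,\varphi),$$
where Cartesian components are differentiated.

Consider the equations $\partial_\rho\mathcal F_1=0$, $\partial_\rho\mathcal F_2=0$, $\mathcal F_4=0$, and the $(\rho,t)$ and $(\rho,\theta)$ components of $\mathcal F_3=0$. They are affine in $U$, since each term of a wedge product in (9) contains at most one $\rho$-derivative. They read
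$$\begin{gathered}
\partial_tz-T_0w-T_0^{-1}(\varpi-z'\cdot\nabla T_0)e_3\doteq R_1,\qquad\langle z\rangle\doteq R_2,\\
Jw^\rho\doteq R_3,\qquad g(w,\partial_t)\doteq R_4,\qquad g(w,\partial_\theta)-\rho\varphi\doteq R_5,
\end{gathered}\tag{11}$$
with $R_i\in\mathcal A^k$. The sign $\doteq$ means that we omit terms linear in $U$ that contain no derivatives of $U$. In the second equation these terms stand under the average. Their coefficients lie in $\mathcal A^k$. They are small in the supremum norm, because $d\alpha_0$, $d\beta_0$, $P$ and $\|(\xi,v,\tau)\|_{C^1}$ are small.

For fixed $(\rho,\theta)$, the full left sides define an operator
$$\mathcal M:H^1(\mathbb T)^3\times L^2(\mathbb T)^3\times\mathbb R^2\to L^2(\mathbb T)^3\times\mathbb R^3\times L^2(\mathbb T)^3.$$
We claim that $\|U\|\lesssim\|\mathcal MU\|$ for every $U$ in its domain. It suffices to prove this without the omitted terms. Write $R=\mathcal MU$.

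Averaging the first equation gives $|\langle w^\theta\rangle|\lesssim\|R\|$. The last gives $|\varphi|\lesssim\|w\|+\|R\|$. Expanding $g(w,w)$ as in Step 3 of Lemma 4, we get
$$\|w\|^2\lesssim\|R\|\,\|w\|+|\varphi|\,|\langle w^\theta\rangle|\lesssim\|R\|\big(\|w\|+\|R\|\big).$$
This bounds $w$ and $\varphi$. The first two equations then bound $\varpi$ and $z$, proving the claim.

It follows that our solution satisfies $U=(\mathcal M^*\mathcal M)^{-1}\mathcal M^*R$. As a Hilbert-space-valued function of $(\rho,\theta)$, it therefore has continuous derivatives $\partial_\rho^l\partial_\theta^i$ for $l\le k$ and all $i$. In particular $\varpi,\varphi\in\mathcal A^k$, and these derivatives of $z$ are continuous in all three variables.

The last three equations in (11) can be solved pointwise for $w$, as an affine function of $z$ with coefficients in $\mathcal A^k$. The first then expresses $\partial_tz$ in the same way. Repeated differentiation in $t$ gives $z,w\in\mathcal A^k$. Hence $\xi,v,\tau\in\mathcal A^{k+1}$.

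The smallness used does not depend on $k$. By induction, $u$ is $C^\infty$ up to the boundary. Theorem 3 is proved. ∎

## 6. Approximate solutions around any closed curve

After a dilation, we may assume that $\Gamma$ has length $1/n$. Its arclength parametrization $\gamma(s)$, $s\in\mathbb T$, covers it $n$ times. In this section primes denote $s$-derivatives and $\langle\cdot\rangle$ is the $s$-average. Let $R_\phi$ be rotation by $\phi$, and put
$$\mathcal R(y,s)=(R_{-2\pi\iota}\,y,\ s+1/n).$$
This map generates a free action of $\mathbb Z/n$.

### The linear frame

Let $Q(s):\mathbb R^2\to\gamma'(s)^\perp$, $s\in\mathbb R$, be a positively oriented parallel orthonormal frame. Thus $Q^TQ'=0$, and $Q(s+1/n)=Q(s)R_{\vartheta_0}$ for some $\vartheta_0$.

Choose $\Theta>2\pi$ with $\Theta+\vartheta_0\in2\pi\mathbb Z$. Define $c>1$ and $\nu>0$ by
$$c=\cosh2\nu=\frac{\Theta}{2\pi(1-\iota)}.$$
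Choose a smooth function $\vartheta$ with $\vartheta(s+1/n)=\vartheta(s)+\Theta$ that is constant on a short open interval $I$ where $\gamma''\ne0$. Put
$$A=Q\,R_\vartheta\,D_\nu\,R_{-\vartheta/c},\qquad D_\nu=\operatorname{diag}(e^\nu,e^{-\nu}).$$
This is Mercier's rotating ellipse. We have $A(s+1/n)=A(s)R_{2\pi\iota}$, so $\gamma(s)+A(s)y$ is $\mathcal R$-invariant.

With $j=R_{\pi/2}$ we have $D_\nu jD_\nu=j$, and hence
$$A^TA'=\vartheta'\,R_{\vartheta/c}\big(j-c^{-1}D_\nu^2j\big)R_{-\vartheta/c}.$$
The antisymmetric part of $D_\nu^2j$ is $cj$. So $A^TA'$ is symmetric.

Let $H(s)=A^TA$, so that $\det H=1$, and let $\Delta_s=(H^{-1})^{ab}\partial_a\partial_b$. Identifying $\mathbb R^2$ with $\mathbb C$, put $l_s(y)=D_\nu R_{-\vartheta/c}\,y$. Then $|l_s(y)|^2=y\cdot Hy$, and $\Delta_s(l_s^d)=0$ for every $d$. Let $\mathcal P_d$ be the space of real homogeneous polynomials in $y$ of degree $d$.

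**Lemma 6.** For $d\ge2$ and every smooth $r:\mathbb T\to\mathcal P_{d-2}$, there is a smooth $\chi:\mathbb T\to\mathcal P_d$ with $\Delta_s\partial_s\chi=r$.

*Proof.* Since $\Delta_s:\mathcal P_d\to\mathcal P_{d-2}$ is onto, there is a smooth periodic $\psi$ with $\Delta_s\psi=r$. We must correct $\psi$ to have mean zero. It suffices to show that every element of $\mathcal P_d$ is the mean of a smooth family annihilated by $\Delta_s$.

These means form a linear subspace of $\mathcal P_d$, which is closed. Using families concentrated near one point $s$, we see that it contains $\operatorname{Re}l_s^d$ and $\operatorname{Im}l_s^d$ for every $s$.

The unimodular matrix $H(s)$ takes infinitely many values. Hence there are $d+1$ pairwise non-proportional forms $l_s$. By the Vandermonde determinant, their $d$-th powers span $\mathcal P_d\otimes\mathbb C$. ∎

### Expansion to any order

For a map $\Psi=\gamma+Ay+O(\rho^2)$ into $\mathbb R^3$, let $g$ be the pulled-back Euclidean metric near $y=0$. Then $J=\det D\Psi=1+O(\rho)$. The field $B=J^{-1}\partial_s$ has
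$$\beta=\sigma,\qquad\alpha=J^{-1}\,\partial_s\Psi\cdot d\Psi.$$
Put $\zeta=\frac14\rho^2(y^1dy^2-y^2dy^1)$, so that $d\zeta=\rho^2\sigma$.

**Proposition 7.** For each $K\ge4$ there are smooth $\mathcal R$-invariant maps $\Psi=\gamma+Ay+O(\rho^2)$ into $\mathbb R^3$ and $\Phi$ into $\mathbb R$, polynomial in $y$ and in a parameter $\delta\in[0,1]$, such that
$$E:=\alpha-ds-d\Phi-\delta\zeta=O(\rho^{K-1}),\qquad\langle J\rangle=1+\rho^2+O(\rho^3),$$
uniformly in $\delta$.

*Proof.* We arrange inductively, for $k=2,\dots,K$, that the components of $E$ satisfy
$$E_s=O(\rho^{k-1}),\qquad E_a=O(\rho^k)\quad(a=1,2). \tag{12}$$
For $k=2$, take $\Psi=\gamma+Ay$ and $\Phi=\Phi_2:=\frac12\,y\cdot A^TA'y$. Then $\alpha_s=1+O(\rho)$ and $\alpha_a=(A^TA'y)_a+O(\rho^2)$. So (12) follows from the symmetry of $A^TA'$.

**Inductive step.** Assume (12) for some $k\ge2$. Let $\xi:\mathbb T\to\mathcal P_k^2$ and $\phi:\mathbb T\to\mathcal P_{k+1}$ be smooth, and put $S(y,s)=(y+\xi,s)$. Replace $\Psi$ by $\Psi\circ S$ and $\Phi$ by $(\Phi+\phi)\circ S$. With $G=g/J$, the new error is
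$$S^*\big(E+G(w-e_3)-d\phi\big)+\delta(S^*\zeta-\zeta),\qquad w\circ S=\frac{(\partial_s\xi,1)}{\det(I+D_y\xi)}.$$
The last term satisfies the bounds (12) with $k+1$ in place of $k$, and $S^*$ preserves those bounds. Moreover,
$$w-e_3=\big(\partial_s\xi+O(\rho^{k+1}),\ -\operatorname{div}\xi+O(\rho^k)\big),\qquad G=\operatorname{diag}(H,1)+O(\rho).$$
Denote homogeneous Taylor terms by superscripts. It suffices to solve
$$\operatorname{div}\xi=E_s^{(k-1)},\qquad (H\partial_s\xi)_a-\partial_a\phi=G_{as}^{(1)}E_s^{(k-1)}-E_a^{(k)}. \tag{13}$$

The first equation holds for
$$\xi=\frac{E_s^{(k-1)}}{k+1}\,y+\nabla^\perp\chi,\qquad\chi:\mathbb T\to\mathcal P_{k+1},$$
where $\nabla^\perp=(-\partial_2,\partial_1)$. The second is solvable for $\phi$ exactly when its planar curl holds. Since $\det H=1$, the curl of $H\nabla^\perp\partial_s\chi$ is $\Delta_s\partial_s\chi$. Lemma 6 therefore solves (13).

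The right sides of (13) are polynomial in $\delta$, and we solve coefficient by coefficient. The system is linear and $\mathcal R$-invariant, so averaging over the group gives an equivariant solution. This completes the induction.

**The mean of $J$.** Now let $\xi$ be the quadratic field chosen in the first step, which does not involve $\delta$. The final maps satisfy
$$\Psi=\gamma+A(y+\xi)+O(\rho^3),\qquad\Phi=\Phi_2+O(\rho^3).$$
Since $K\ge4$,
$$J=\frac{|\partial_s\Psi|^2}{\alpha_s}=\frac{|\partial_s\Psi|^2}{1+\partial_s\Phi_2}+O(\rho^3).$$
Thus the quadratic part of $\langle J\rangle$ is $-2\langle A^T\gamma''\cdot\xi\rangle$ plus a term independent of $\xi$.

On $I$ the form $l=l_s$ is constant. Take $\chi_0=\operatorname{Re}l^3$ or $\operatorname{Im}l^3$, and $\psi\in C_c^\infty(I)$. Then $\psi(s)\nabla^\perp\chi_0$, with a suitable $\phi$, solves the homogeneous version of (13). We may therefore add the sum of its $n$ translates under $\mathcal R$ to $\xi$. With $\Delta$ the ordinary Laplacian in $y$, this changes $\Delta\langle J\rangle(0)$ by
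$$-2n\int_I\psi\,A^T\gamma''\cdot\nabla^\perp\Delta\chi_0\,ds.$$

We have $\Delta l^3=6(e^{2\nu}-e^{-2\nu})\,l$, so the two possible vectors $\nabla^\perp\Delta\chi_0$ span $\mathbb R^2$. Also $A^T\gamma''\ne0$ on $I$. Hence we can arrange $\Delta\langle J\rangle(0)=4$. Finally, $\langle J\rangle$ is invariant under a rotation of order $n\ge3$, so its 2-jet is $1+\rho^2$. ∎

## 7. Proofs of Theorems 1 and 2

### Rescaling

Apply Proposition 7 with $K=9N+22$. Define a new coordinate $t$ by letting $t-s$ be the mean-zero $s$-primitive of $J/\langle J\rangle-1$. This change commutes with $\mathcal R$ and turns $J^{-1}\partial_s$ into $\langle J\rangle^{-1}\partial_t$. Next replace $y$ by $\varepsilon y$, and set
$$\delta=\varepsilon^{6N},\qquad\Lambda=\varepsilon^{-3},\qquad F_0=\delta\varepsilon^4\rho^2.$$

We obtain an invariant map $\Psi^\varepsilon:M'\to\mathbb R^3$. For small $\varepsilon$ it induces an embedding of $M'/\mathcal R$ as a tubular neighbourhood of $\Gamma$. Put $\Omega_0=\Psi^\varepsilon(M)$.

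The pulled-back metric and its inverse are $O(\varepsilon^{-2})$ in every $C^k$ norm. With $T_0^\varepsilon(y)=\langle J\rangle(\varepsilon y)$, Proposition 7 gives, in every $C^k$ norm,
$$T_0^\varepsilon=1+\varepsilon^2\rho^2+O(\varepsilon^3),\qquad\beta_0=\varepsilon^2\sigma,\qquad d\alpha_0-F_0\sigma=O(\varepsilon^{9N+21}).$$
The volume density in the new coordinates is $\varepsilon^2T_0^\varepsilon$.

Fix $\varepsilon$ small. Consider any smooth triple $(\Psi,T_0,P)$, with $\Psi$ and $T_0$ invariant, that is sufficiently close to $(\Psi^\varepsilon,T_0^\varepsilon,0)$ in $C^{13}\times C^{12}\times C^{10}[0,2\Lambda]$. Then $\Psi$ still embeds $M'/\mathcal R$. By continuity, its metric satisfies the hypotheses of Theorem 3, with
$$\mathcal E\le\varepsilon^{9N+20},\qquad\|T_0-1-\varepsilon^2\rho^2\|_{C^2}=O(\varepsilon^3),\qquad\|\varepsilon^{-2}J-1\|_{C^3}=O(\varepsilon).$$
We call such a triple *admissible*. Theorem 3 gives an exact invariant solution, and the right side of (4) is at most $\delta\varepsilon^{20}$.

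### Geometry of the solution

The map $\Psi\circ X$ identifies $M/\mathcal R$ with $\Psi(M)$. It carries $T^{-1}\partial_t$ to a smooth nonvanishing solution of (1). The circle $y=0$ gives the axis, and the surfaces $\rho=\text{const}$ give the invariant tori. Since $(y,1/n)$ is identified with $(R_{2\pi\iota}y,0)$, the return map is the rotation by $2\pi\iota$.

We have $X^*\beta=m_*\sigma$ with $m_*=J(X)\det DX/T$. Because $d\beta=0$, the function $m_*$ depends only on $y$. By (4), $\varepsilon^{-2}m_*=1+O(\varepsilon)$ in $C^2$. If $P=0$, then (3) says that $d\alpha=f\beta$ with $f\circ X=F/m_*$.

Define
$$q_1=\frac{F}{\delta\varepsilon^2m_*},\qquad q_2=\frac{T-1}{\varepsilon^2}.$$
By (4), both functions equal $\rho^2+O(\varepsilon)$ in $C^2(D)$, so they have positive definite Hessian. Both are invariant under $R_{2\pi\iota}$, so their only critical point is $y=0$.

Consequently, for $q_i(0)<c\le1-\eta/2$, the set $\{q_i\le c\}$ is a smooth invariant convex disc in the interior of $D$. It defines a solid torus in $\Psi(M)$ on which $q_i$ is nested. The volume density $m_*T$ is constant up to a factor $1+O(\varepsilon)$. For $c=1-\eta/2$, this solid torus therefore has volume fraction $1-\eta/2+O(\varepsilon)\ge1-\eta$.

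### Proof of Theorem 1

Take $\Psi=\Xi\circ\Psi^\varepsilon$ and $T_0=T_0^\varepsilon$, so that $\Psi(M)=\Omega$. If $r_0$ is small enough, the triple $(\Psi,T_0,P)$ is admissible for all sufficiently small $P$.

The choice $P=0$ gives (a), with factor $\delta\varepsilon^2q_1$.

For (b), take any smooth function $\Pi$ with $\Pi'<0$ on $(-\infty,1-\eta/2)$ and $\Pi=0$ on $[1-\eta/2,\infty)$. For small $\lambda>0$ put
$$P(T)=\lambda\,\Pi\big((T-1)/\varepsilon^2\big).$$
The pressure is then $\lambda\Pi(q_2)$, which has all the stated properties. Continuity in $\lambda$, including at $\lambda=0$, is assertion 1 of Theorem 3. ∎

### Proof of Theorem 2

Approximate $\Psi^\varepsilon$ by a map polynomial in $y$ and trigonometric-polynomial in $t$, and approximate $T_0^\varepsilon$ by a polynomial. Averaging over $\mathcal R$ gives analytic invariant $\Psi$ and $T_0$, admissible together with every sufficiently small $P$.

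For $P=0$, restrict the solution to $\{q_1\le\frac12\}$. For $P(T)=-\lambda T$ with $\lambda>0$ small, restrict it to $\{q_2\le\frac12\}$. These invariant solid tori lie in the interior of $\Psi(M)$, where the solution is analytic. The factor, respectively the pressure, is nested on them. Their cores are isotopic to $\Gamma$, and they tend to $\Gamma$ in the Hausdorff distance as $\varepsilon\to0$.

For the last assertion, suppose that compact sets $V_j\to\Gamma$ are preserved by nontrivial isometries. Such an isometry cannot be a translation. Some power of it therefore has linear part $O_j$ with $\|O_j-I\|\ge1$. These powers preserve $V_j$, so they form a bounded sequence. A subsequence converges to a nontrivial isometry preserving $\Gamma$. ∎

**Remark.** Theorem 3 is not limited to thin tubes. In any smooth solid torus of revolution, with cylindrical coordinates $(r,\phi,z)$, the field $\nabla\phi$ satisfies its hypotheses with $T_0=2\pi r^2$ and $F_0=0$. Hence every sufficiently nearby domain carries smooth equilibria with closed field lines and nonconstant pressure $\lambda T$. This removes the mirror symmetry from Lortz's theorem near axisymmetric domains. As in that theorem, this pressure need not be constant on the boundary.
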